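\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\bN}{\mathbf N}
\newcommand{\bh}{\mathbf h}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
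\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}

\title[Viscous and long-time desingularization]{Viscous and long-time desingularization\\ of vortex sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the vanishing viscosity limit for closed analytic vortex sheets in any dimension. If the initial vorticity is the sheet itself, or a tangentially analytic layer of thickness $\ep$ around it, the Navier--Stokes velocity stays within $C(\ep^{1/2}+(\nu t)^{1/4})$ of the velocity of the inviscid sheet in $L^2$, on a time interval independent of $\ep$ and of the viscosity~$\nu$. No relation between $\ep$ and $\nu$ is assumed, and the rate in $\nu t$ is optimal for every nontrivial sheet. In the plane, we also show that every smooth closed solution of the Birkhoff--Rott equation is a strong $L^2$ limit of smooth Euler flows with compactly supported vorticity on its whole interval of existence.
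\end{abstract}

\maketitle

\section{Introduction}

An incompressible fluid in $\R^d$ with viscosity $\nu\geq0$ is governed by
\begin{equation}\label{E.NS}
\pd_tu+u\cdot\nabla u+\nabla p=\nu\Delta u\,,\qquad \Div u=0\,,\qquad u(\cdot,0)=u^0\,.
\end{equation}
These are the Navier--Stokes equations if $\nu>0$ and the Euler equations if $\nu=0$. In the plane, the velocity is recovered from the vorticity $\om$ as $u=K*\om$, where $K(x):=x^\perp/(2\pi|x|^2)$.

A basic problem is to justify the reduced models that describe concentrated vorticity. For point vortices, this was done by Marchioro and Pulvirenti~\cite{MP} for ideal fluids and by Gallay~\cite{Gallay} for slightly viscous ones. We are interested in vortex sheets, which in the plane are vorticities of the form
\begin{equation}\label{E.sheet}
\om_\sing(x,t):=\int_\T\varpi(s)\,\delta_0(x-\ga(s,t))\dd s\,,\qquad u_\sing:=K*\om_\sing\,.
\end{equation}
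Here $\T:=\R/\mathbb Z$, $\delta_0$ is the Dirac mass, and the closed curve $\ga$ solves the Birkhoff--Rott equation
\begin{equation}\label{E.BR}
\pd_t\ga(s,t)=\mathrm{p.v.}\int_\T K(\ga(s,t)-\ga(\varsigma,t))\,\varpi(\varsigma)\dd\varsigma\,,\qquad \ga(\cdot,0)=\Ga\,.
\end{equation}
We have chosen the parametrization in which the density $\varpi$ does not depend on time.

Because of the Kelvin--Helmholtz instability, \eqref{E.BR} is ill-posed in Sobolev spaces~\cite{CO}, and its regular solutions are forced to be analytic where the density does not vanish~\cite{Lebeau,Wu}. For analytic data it is locally well-posed, and so is its three-dimensional counterpart~\cite{SSBF}. When $\varpi\geq0$, mollified and viscous approximations converge along subsequences to weak Euler flows~\cite{Delort,Majda}, but these compactness arguments do not identify the limit with~\eqref{E.sheet}.

For $\nu=0$, the short-time convergence of thin vortex layers to an analytic sheet was proved by Benedetto and Pulvirenti~\cite{BP} for almost flat patches, and by Caflisch, Lombardo and Sammartino~\cite{CLS} for analytic layers around a graph. The closest work to ours is that of Enciso, Fern\'andez and Meyer~\cite{EFM}. They treat any closed embedded analytic curve $\Ga$, parametrized by arclength, and data such as
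\begin{equation}\label{E.layer}
\om^0_\ep(x):=\int_{-1}^1\int_\T\varpi(s)\,\chi(l)\,\delta_0\big(x-\Ga(s)-\ep l\dot\Ga(s)^\perp\big)\dd s\dd l\,,
\end{equation}
where $\chi\in C_c^\infty((-1,1))$ has integral one. Their theorem says that the Euler vorticity converges to $\om_\sing$ in distributions as $\ep\to0$, on a short time interval independent of~$\ep$. They have since extended it to three dimensions~\cite{EFM3}.

These results leave two questions open. The first, raised explicitly in~\cite{EFM}, is whether the sheet is also the limit of viscous flows that start from the sheet itself or from a thin layer. Equations for the viscous profile were derived and solved for analytic data by Caflisch and Sammartino~\cite{CS}, but their justification is described as open in the survey~\cite{MM}. We know of no proof of convergence outside symmetric situations in which \eqref{E.NS} reduces to the heat equation. The second question is whether a sheet can be desingularized for as long as it exists.

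Our first result answers the first question. We state it here in the plane; Theorem~\ref{T.main} covers all dimensions and more general layers. Note that \eqref{E.layer} with $\ep=0$ is the sheet itself.

\begin{theorem}\label{T.intro1}
Let $\Ga$ and $\varpi$ be analytic. For $(\ep,\nu)\neq(0,0)$, let $u_{\ep,\nu}$ be the solution of~\eqref{E.NS} with initial vorticity~\eqref{E.layer}. There are $T,\ep_0,C>0$ such that
\[
\|u_{\ep,\nu}(t)-u_\sing(t)\|_{L^2(\R^2)}\leq C\big(\ep^{1/2}+(\nu t)^{1/4}\big)
\]
for all $\ep\in[0,\ep_0]$, $\nu\in[0,1]$ and $t\in[0,T]$. If $\varpi\not\equiv0$, the left-hand side is at least $(\nu t)^{1/4}/C$.
\end{theorem}

Our second result answers the second question in the plane; see Theorem~\ref{T.long} for a precise version.

\begin{theorem}\label{T.intro2}
Let $\ga$ be a smooth solution of \eqref{E.BR} on $[0,T_*)$, $T_*\leq\infty$, made of closed embedded curves. There are smooth Euler flows $u_k$ with compactly supported vorticity such that $\|u_k(t)-u_\sing(t)\|_{L^2(\R^2)}\to0$ locally uniformly on $[0,T_*)$.
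\end{theorem}

The two theorems use different approximations. The vorticities in Theorem~\ref{T.intro2} are chains of small vortices, placed so that the instability is not triggered. We do not prove that the flows in Theorem~\ref{T.intro1} converge on all of $[0,T_*)$, and we do not know whether this is true.

The proof of Theorem~\ref{T.intro1} starts from the observation of~\cite{EFM} that analyticity is only needed along the layer. Since viscosity moves vorticity from one leaf of the layer to another, we work with the velocity, which we only require to be bounded and tangentially analytic. We straighten the leaves by a change of variables that itself solves a heat equation. In the new variables the inviscid terms lose one tangential derivative and no normal derivative, while the viscous terms are a small perturbation of the Laplacian. A Cauchy--Kovalevskaya iteration in the style of Nishida~\cite{Nishida} can then be combined with maximal regularity in interpolation spaces~\cite{Lunardi} at the scale $\sqrt{\nu t}$. The bound for the pressure is a version of Chemin's estimate for striated regularity~\cite{Chemin}. For conormal analyticity near a fixed boundary, see~\cite{IKS}.

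For Theorem~\ref{T.intro2}, we replace the sheet by $N$ point vortices. The convergence of this scheme as an initial value problem was studied for analytic perturbations of a flat sheet in~\cite{CL,CHL}; the second paper gets close to the singularity time in that setting. We do not prescribe the initial positions. We then only need a right inverse of the linearized system that is bounded uniformly in $N$, and this follows from a Carleman estimate of the kind used for backward uniqueness~\cite{AN}. To replace the points by vortices of negligible self-energy, we adapt the confinement argument of Meyer~\cite{Meyer}.

Section~\ref{S.setup} contains the precise statements. They are proved in Sections~\ref{S.proof1} and~\ref{S.proof2}, assuming several auxiliary results. Those needed for the first theorem are established in Sections~\ref{S.geo} and~\ref{S.kernel}, and those needed for the second in Section~\ref{S.vortex}.

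\section{Geometric setup and main results}\label{S.setup}

Let $d\geq2$ and let $\Ga\subset\R^d$ be a compact connected embedded analytic hypersurface. The signed distance $n$ to $\Ga$ and the nearest point projection $\pi$ are analytic in a neighborhood of the closure of some tube $U_\Ga:=\{|n|<R_0\}$. In $U_\Ga$ we use the tangential derivatives
\begin{equation}\label{E.Zloc}
Z_j:=\pd_j-\pd_jn\,\nabla n\cdot\nabla\,,\qquad 1\leq j\leq d\,.
\end{equation}
For a word $I=(j_1,\dots,j_m)$ we write $|I|:=m$ and $Z^I:=Z_{j_1}\cdots Z_{j_m}$. We say that $f\in\cA_M$ if
\[
\|Z^If\|_{L^\infty(U_\Ga)}\leq M^{|I|+1}|I|!\qquad\text{for all }I\,.
\]
This imposes no regularity in the normal direction.

We identify vector fields with 1-forms, so that the vorticity of $u$ is the 2-form $\mathrm du$. We denote the Leray projector by $\PP$ and set $q:=2+4/d$. A weak solution of~\eqref{E.NS} is a divergence-free field in $L^\infty((0,T),L^q\cap L^\infty)$ that satisfies the equation, with its initial condition, against divergence-free test fields.

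An analytic vortex sheet on $\Ga$ is given by a closed analytic 1-form $\alpha$ on $\Ga$. Its vorticity is
\[
\om^0_\sing:=\delta_0(n)\,\pi^*\alpha\wedge\mathrm dn\,,
\]
and $u^0_\sing$ denotes the divergence-free field in $L^q$ with this vorticity. In the plane, $\alpha=\varpi\dd s$ and $\nabla n=\dot\Ga^\perp$ on~$\Ga$. For $\ep\geq0$, an \emph{$(\ep,M)$-layer} is a vorticity of the form
\begin{equation}\label{E.data}
\om^0:=\Phi^0_*\big(\om^0_\sing+\mathrm da\big)\,,\qquad \Phi^0(x):=x+\ep\,\eta(\pi(x))\nabla n(x)\,,
\end{equation}
where $a\in\cA_M$ is a vector field vanishing for $|n|>\ep$, and $\eta$ is a function on $\Ga$ with $\eta\circ\pi\in\cA_M$. We call the layer \emph{regular} if $\ep>0$ and $\om^0_\sing+\mathrm da$ is a constant multiple of an element of $\cA_M$. The constant may depend on $\ep$ in any way.

\begin{theorem}\label{T.main}
Given $\Ga$, $\alpha$ and $M$, there are $T,\ep_0,C>0$ and a weak Euler flow $u_\sing$ on $[0,T]$ with datum $u^0_\sing$, which is irrotational outside an analytic hypersurface $\Ga_t$ and analytic up to $\Ga_t$ on each side, with the following properties. For all $\ep\in[0,\ep_0]$, all $\nu\in[0,1]$ and every $(\ep,M)$-layer $\om^0$:
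\begin{itemize}
\item[\rm(i)] There is a weak solution $u$ of \eqref{E.NS} on $[0,T]$ with initial vorticity $\om^0$ and $\|u(t)\|_{L^q\cap L^\infty}\leq C$. If $\nu>0$, it is unique, it is smooth for $t>0$, and $\|\nabla u(t)\|_{L^\infty}\leq C(\nu t)^{-1/2}$.
\item[\rm(ii)] If $\nu=0$ and the layer is regular, $u$ is the unique Lipschitz solution. It is smooth if $\om^0$ is, and its vorticity is supported within distance $C\ep$ of $\Ga_t$.
\item[\rm(iii)] For all $t\in[0,T]$,
\[
\|u(t)-u_\sing(t)\|_{L^2(\R^d)}^2+\sup_{x\in\R^d}\|u(t)-u_\sing(t)\|_{L^1(B_1(x))}\leq C\big(\ep+\sqrt{\nu t}\,\big)\,.
\]
\item[\rm(iv)] If $\alpha\not\equiv0$, then $\|u(t)-u_\sing(t)\|^2_{L^2(\R^d)}\geq\sqrt{\nu t}/C$ for all $t\in[0,T]$.
\end{itemize}
For $d=2$, $u_\sing$ is given by \eqref{E.sheet} and the analytic solution of~\eqref{E.BR}.
\end{theorem}

\begin{remark}
The general data of \cite{EFM} place densities $\varpi_l(s)$, uniformly analytic in $s$, on the curves $n=\ep(l+\eta(s))$, $|l|\leq1$. These are regular layers for the sheet with density $\varpi=\int_{-1}^1\varpi_l\dd l$: extend $\varpi_l$ by zero for $|l|>1$ and take
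\[
a=\Big(\varpi(s)\one_{n>0}-\int_{-\infty}^{n/\ep}\varpi_l(s)\dd l\Big)\nabla s\,.
\]
Thus Theorem~\ref{T.main} implies Theorem~\ref{T.intro1}, whose case $\nu=0$ contains \cite[Theorem~1.1]{EFM}. For $d\geq3$, the existence of the Navier--Stokes flow on a uniform time interval is part of the statement.
\end{remark}

\begin{theorem}\label{T.long}
Let $\varpi\in C^\infty(\T)$ and let $\ga\in C^\infty(\T\times[0,T_*),\R^2)$ solve \eqref{E.BR}, with $\ga(\cdot,t)$ an embedding for each $t$. There are $\om_k^0\in C_c^\infty(\R^2)$ and $\nu_k>0$ such that the solutions $u_{k,\nu}$ of~\eqref{E.NS} with initial vorticity $\om^0_k$ satisfy the following, as $k\to\infty$, for every $T<T_*$:
\begin{itemize}
\item[\rm(i)] $\sup_{0\leq\nu\leq\nu_k}\sup_{0\leq t\leq T}\|u_{k,\nu}(t)-u_\sing(t)\|_{L^2(\R^2)}\to0$.
\item[\rm(ii)] The vorticity of $u_{k,0}(t)$ is supported within distance $o(1)$ of $\ga(\T,t)$, uniformly on $[0,T]$.
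\item[\rm(iii)] $\|\om_k^0\|_{L^1}\to\|\varpi\|_{L^1(\T)}$, and $\om^0_k\geq0$ if $\varpi\geq0$.
\end{itemize}
\end{theorem}

\section{Proof of the vanishing viscosity limit}\label{S.proof1}

In this section we prove Theorem~\ref{T.main}. Implicit constants depend only on $\Ga$, $\alpha$ and $M$. We enlarge $M$ so that $\pi^*\alpha\in\cA_M$, we take $t\leq1$, and we sum over repeated indices.

\subsection*{Step 1: The effective system}
We first extend the foliation by parallel hypersurfaces to the whole space. The next lemma is proved in Section~\ref{S.geo}.

\begin{lemma}\label{L.phi}
There are $n_0>0$ and $\vp\in C^{10}(\R^d)$ with the following properties. The set $\{|\vp|\leq3n_0\}$ is a compact subset of $U_\Ga$ without critical points of $\vp$, and $\vp=n$ on $\{|n|\leq n_0/2\}$. Moreover, $\vp$ is analytic up to the boundary in each of the regions into which the hypersurfaces $|\vp|=n_0/2$ and $|\vp|=n_0$ divide the sphere $\R^d\cup\{\infty\}$.
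\end{lemma}

We set
\[
\bN:=\frac{\nabla\vp}{|\nabla\vp|^2+(\vp^2-n_0^2)_+^{11}}\,,\qquad\theta:=\bN\cdot\nabla\vp\,,\qquad Z_j:=\pd_j-\pd_j\vp\;\bN\cdot\nabla\,.
\]
Near $\Ga$ this agrees with \eqref{E.Zloc}. We have
\begin{equation}\label{E.NZ}
Z_j\vp=(1-\theta)\pd_j\vp\,,\qquad \bN\cdot Z=(1-\theta)\,\bN\cdot\nabla\,.
\end{equation}
Hence the fields $Z_j$ are tangent to the level sets of $\vp$ where $|\vp|\leq n_0$, and they span all directions elsewhere. If $\Div V=0$, then $\pd_i\vp\,\bN\cdot\nabla V_i=-Z_iV_i$, and therefore
\begin{equation}\label{E.key}
\pd_j(V\cdot\nabla\vp)=Z_j(V\cdot\nabla\vp)+\pd_j\vp\,\big(V_i\,\bN\cdot\nabla\pd_i\vp-Z_iV_i\big)\,.
\end{equation}
That is, the full gradient of the normal component only involves $V$ and $ZV$.

For a scalar function $h(x,t)$ such that $\bh:=(h,\nabla h)$ is small, let
\[
\Phi:=x+h\bN\,,\qquad A:=D\Phi=A_0+\bN\otimes\nabla h\,,\qquad A_0:=\Id+hD\bN\,,
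\]
and let $J:=\det A$, $(g^{kl}):=A^{-1}A^{-T}$ and $G:=J^{-1}A^TA$. Given a velocity $u$, we define
\[
U:=u\circ\Phi\,,\qquad V:=JA^{-1}U\,,\qquad W:=\PP(A^TU)\,.
\]
By the Piola identity, $u$ is divergence-free if and only if $V$ is. In this case $W=V+\PP((G-\Id)V)$, so
\begin{equation}\label{E.VU}
V=\sum_{k\geq0}\big(-\PP(G-\Id)\big)^kW\,,\qquad U=J^{-1}AV\,.
\end{equation}
Our unknown is $w:=(\bh,W)$, with $\Div W=0$, and from now on $V$ and $U$ are defined by~\eqref{E.VU}. The momentum equation becomes $\PP(A^T\cM)=0$, where
\[
\cM:=\pd_tU+b\cdot\nabla U-\nu J^{-1}\pd_k(Jg^{kl}\pd_lU)\,,\qquad b:=A^{-1}(U-\pd_t\Phi)\,.
\]

We are free to choose $h$, and we require that
\begin{equation}\label{E.h}
\pd_th-\nu\Delta h=H:=\frac{V\cdot\nabla\vp}{\kappa}\,,\qquad \kappa:=1-\theta+\nabla\vp\cdot\adj(A_0)\bN\,.
\end{equation}
Note that $\kappa$ is a polynomial in $h$ that equals $1$ at $h=0$ and does not involve $\nabla h$. By Cramer's rule, $\adj(A)\bN=\adj(A_0)\bN$. Thus $b=b_0-\nu\Delta h\,A^{-1}\bN$, where $b_0:=J^{-1}(V-H\adj(A_0)\bN)$ satisfies $b_0\cdot\nabla\vp=(1-\theta)H/J$. By~\eqref{E.NZ},
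\begin{equation}\label{E.beta}
b_0\cdot\nabla=\beta\cdot Z\,,\qquad\beta:=b_0+J^{-1}H\bN\,.
\end{equation}
The product rule now gives
\begin{equation}\label{E.identity}
(\pd_t-\nu\Delta)(A^TU)=A^T\cM+D(H\bN)^TU-A^T(\beta\cdot Z)U+\nu(\pd_k\cS^k+\cR)\,,
\end{equation}
with $\cS^k:=(g^{kl}-\Id^{kl})A^T\pd_lU$ and
\begin{align*}
\cR:={}&\Delta h\,A^T(A^{-1}\bN\cdot\nabla)U-\big[D(2\pd_kh\,\pd_k\bN+h\Delta\bN)\big]^TU\\
&+J^{-1}\pd_kJ\,g^{kl}A^T\pd_lU-(g^{kl}+\Id^{kl})\,\pd_kA^T\pd_lU\,.
\end{align*}
We arrive at the effective system
\begin{equation}\label{E.system}
\pd_tw-\nu\Delta w=F(w)+\nu\big(0,\PP(\pd_k\cS^k+\cR)\big)\,,
\end{equation}
where $F(w):=\big((H,\nabla H),\,\PP[D(H\bN)^TU-A^T(\beta\cdot Z)U]\big)$. We shall only use three features of it:
\begin{itemize}
\item By \eqref{E.key}, $F$ is built from $\bh$, $V$ and $U$, with at most one derivative $Z_j$ in each term and no other derivatives.
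\item $\cS$ is $\nabla U$ times a function of $(x,\bh)$ that vanishes at $\bh=0$.
\item Each term of $\cR$ is a function of $(x,\bh)$, times an entry of $\bh$ or $\nabla\bh$, times an entry of $U$ or $\nabla U$.
\end{itemize}

Fix an even piecewise polynomial cutoff $\chi_0\in C^{10}(\R)$, with breakpoints $\pm n_0/4$ and $\pm n_0/2$, equal to $1$ near $0$ and vanishing outside $[-n_0/2,n_0/2]$. For the layer~\eqref{E.data}, with $\ep<n_0/4$, the initial datum $w_{\rm in}$ is given by
\[
h_{\rm in}:=\ep\,\chi_0(n)\,\eta\circ\pi\,,\qquad W_{\rm in}:=u^0_\sing+\PP a\,.
\]
The velocity that corresponds to $w_{\rm in}$ has vorticity $\om^0$, because its pullback $A^TU$ differs from $W_{\rm in}$ by a gradient. We write $\bar w_{\rm in}:=(0,u^0_\sing)$ for the datum of the sheet.

\subsection*{Step 2: Existence on a uniform time interval}
For a Banach space $E$ of functions on $\R^d$, let $E_\rho$ be the space with norm
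\[
\|f\|_{E_\rho}:=\sum_I\frac{\rho^{|I|}}{|I|!}\|Z^If\|_E\,.
\]
We write $\|f\|_{\ell^pL^r}$ for the $L^p$ norm of $x\mapsto\|f\|_{L^r(B_1(x))}$. We use an algebra $X$ to construct solutions and a space $Y$ of $L^1$ type to compare them. The parameter $\delta$ below will be the thickness of the viscous layer. The next two results are proved in Section~\ref{S.kernel}.

\begin{proposition}\label{P.spaces}
There is $\rho_0\in(0,1)$ such that, for each $\delta\in(0,1]$, there are Banach spaces $X\subset L^q\cap L^\infty$ and $Y\subset\ell^2L^1$ with the following properties. Here $E\in\{X,Y\}$, $0\leq\rho'<\rho\leq\rho_0$ and $\|\cdot\|_\rho:=\|\cdot\|_{X_\rho}$. All constants, including those of the embeddings, are independent of $\delta,\rho,\rho'$.
\begin{itemize}
\item[\rm(a)] $\|fg\|_{E_\rho}\lesssim\|f\|_\rho\|g\|_{E_\rho}$ and $\|fg\|_{Y_\rho}\lesssim\|f\|_\rho\|g\|_\rho$. Multiplication by $\vp$, $\bN$ and their derivatives of order at most $8$ is bounded on $E_\rho$.
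\item[\rm(b)] $\|Z_jf\|_{E_{\rho'}}\leq(\rho-\rho')^{-1}\|f\|_{E_\rho}$.
\item[\rm(c)] The operators $\nabla^2\Delta^{-1}$, $e^{\tau\Delta}$ and $\sqrt\tau\,\nabla e^{\tau\Delta}$ are bounded on $E_\rho$, uniformly in $\tau>0$.
\item[\rm(d)] If $0<r\leq\delta$, then $r\|\nabla f\|_{Y_\rho}\lesssim\delta(\|f\|_\rho+r\|\nabla f\|_\rho)$ and $\|e^{r^2\Delta}f-f\|_{Y_\rho}\lesssim\delta\|f\|_\rho$.
\item[\rm(e)] If $\ep\leq\delta$, then $\|W_{\rm in}\|_{\rho_0}\lesssim1$ and $\|\bh_{\rm in}\|_{\rho_0}+\|\nabla\bh_{\rm in}\|_{\rho_0}+\|w_{\rm in}-\bar w_{\rm in}\|_{Y_{\rho_0}}\lesssim\ep$. For a regular layer, $\nabla W_{\rm in}\in X_{\rho_0}$.
\end{itemize}
\end{proposition}

To measure smoothness at a scale $\la\in(0,1]$, let $\mathcal K_\rho(r,f):=\inf_g(\|f-g\|_\rho+r\|\nabla g\|_\rho)$ and
\[
[f]_{\rho,\la}:=\|f\|_\rho+\sup_{0<r\leq\la}(\la/r)^{1/2}\mathcal K_\rho(r,f)\,,\qquad\|f\|_{\rho,\la}:=\|f\|_\rho+\la[\nabla f]_{\rho,\la}\,.
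\]
For $\la=0$ both norms are $\|f\|_\rho$. Clearly $[f]_{\rho,\la}\leq\|f\|_{\rho,\la}$. We set
\[
\la_t:=\sqrt{\nu t}\,,\qquad\cD f(t):=\int_0^te^{\nu(t-\tau)\Delta}f(\tau)\dd\tau\,.
\]
Time integrals are taken in the sense of distributions. All our norms are lower semicontinuous under distributional convergence of locally integrable functions, and Minkowski's inequality holds for them.

\begin{lemma}\label{L.heat}
Both $[\,\cdot\,]_{\rho,\la}$ and $\|\cdot\|_{\rho,\la}$ are algebra norms and satisfy {\rm(b)} and {\rm(c)}, up to uniform constants. Multiplication by $\vp$, $\bN$ and their derivatives of order at most $6$ is bounded for them. Moreover, $\|e^{\nu t\Delta}f\|_{\rho,\la_t}\lesssim\|f\|_\rho$ and
\begin{align}
\|\cD f(t)\|_{\rho,\la_t}&\lesssim\int_0^t\|f(\tau)\|_{\rho,\la_\tau}\dd\tau\,,\label{E.D1}\\
\|\cD f(t)\|_{\rho,\la_t}&\lesssim\sqrt t\,\sup_{\tau\leq t}\sqrt\tau\,\|f(\tau)\|_\rho\,,\label{E.D2}\\
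\|\nu\cD\nabla f(t)\|_{\rho,\la_t}&\lesssim\sup_{\tau\leq t}\la_\tau[f(\tau)]_{\rho,\la_\tau}\,.\label{E.D3}
\end{align}
\end{lemma}

Fix any $\delta\in(0,1]$ with $\delta\geq\ep$. We solve \eqref{E.system} by the iteration
\[
w^0:=e^{\nu t\Delta}w_{\rm in}\,,\qquad w^{k+1}:=w^0+\cT(w^k)\,,\qquad\cT(w):=\cD F(w)+\nu\cD\big(0,\PP(\pd_j\cS^j+\cR)\big)\,.
\]
The iterates do not depend on $\delta$. For $w=(\bh,W)$ we use the norm
\[
\tn{w}_{\rho,t}:=t^{-1/2}\|\bh(t)\|_{\rho,\la_t}+\|W(t)\|_{\rho,\la_t}\,,
\]
which controls $\sqrt\nu\,\|\nabla\bh(t)\|_\rho$. We call $w$ admissible at $(\rho,t)$ if $\tn{w-w^0}_{\rho,t}\leq1$. By (e), this implies
\begin{equation}\label{E.adm}
\|\bh(t)\|_{\rho,\la_t}\lesssim\ep+\sqrt t\,,\qquad\|W(t)\|_{\rho,\la_t}+\sqrt\nu\,\|\nabla\bh(t)\|_\rho\lesssim1\,.
\end{equation}
If $\ep+\sqrt t$ is small, the Neumann series for $J^{-1}$, $\kappa^{-1}$ and $V$ converge. Hence $V$ and $U$ are bounded Lipschitz functions of admissible $w$ in the norm $\|\cdot\|_{\rho,\la_t}$. If $w$ and $\tilde w$ are admissible at $(\rho,t)$ and $v:=w-\tilde w$, the three features listed in Step~1 give, at time~$t$,
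\begin{equation}\label{E.nonlinear}
\begin{aligned}
\|F(w)\|_{\rho',\la_t}&\lesssim(\rho-\rho')^{-1},&\|F(w)-F(\tilde w)\|_{\rho',\la_t}&\lesssim(\rho-\rho')^{-1}\tn v_{\rho,t}\,,\\
\la_t[\cS(w)]_{\rho,\la_t}&\lesssim\ep+\sqrt t\,,&\la_t[\cS(w)-\cS(\tilde w)]_{\rho,\la_t}&\lesssim(\ep+\sqrt t)\tn v_{\rho,t}\,,\\
\nu\sqrt t\,\|\cR(w)\|_\rho&\lesssim1\,,&\nu\sqrt t\,\|\cR(w)-\cR(\tilde w)\|_\rho&\lesssim\tn v_{\rho,t}\,.
\end{aligned}
\end{equation}
In the last line, the worst term is $\nu\sqrt t\,\nabla\bh\,\nabla U=(\sqrt\nu\,\nabla\bh)(\la_t\nabla U)$. We apply \eqref{E.D1} to $F$, \eqref{E.D2} to $\cR$ and \eqref{E.D3} to $\cS$. If $w$ and $\tilde w$ are admissible at $(\rho_\tau,\tau)$ for all $\tau\leq t$, where $\rho_\tau>\rho$, we obtain
\begin{equation}\label{E.contraction}
\tn{\cT(w)-\cT(\tilde w)}_{\rho,t}\lesssim\int_0^t\frac{\tn v_{\rho_\tau,\tau}}{\rho_\tau-\rho}\,\frac{\mathrm d\tau}{\sqrt\tau}+(\ep+\sqrt t)\sup_{\tau\leq t}\tn v_{\rho,\tau}\,.
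\end{equation}

For a large constant $\Lambda$, let
\[
d_k(\rho,t):=\rho_0\big(\tfrac14+2^{-k-2}\big)-\rho-\Lambda\sqrt t\,,\qquad m_k:=\sup_{\{d_k>0\}}d_k(\rho,t)\,\tn{w^{k+1}-w^k}_{\rho,t}\,.
\]
On $\{d_0>0\}$ we have $\sqrt t\leq1/\Lambda$, so \eqref{E.nonlinear} gives $m_0\lesssim\ep+1/\Lambda$. Suppose that $m_j\leq4^{-j}m_0$ for $j\leq k$. On $\{d_{k+1}>0\}$ we have $d_j\geq2^{-j-3}\rho_0$ for $j\leq k$, and therefore
\[
\sum_{j\leq k}\tn{w^{j+1}-w^j}_{\rho,t}\leq\sum_{j\leq k}2^{3-j}m_0/\rho_0\leq1
\]
if $\ep_0$ and $1/\Lambda$ are small. Thus $w^k$ and $w^{k+1}$ are admissible there. We use \eqref{E.contraction} with $\rho_\tau:=\rho+\frac12d_{k+1}(\rho,\tau)$. Since
\[
\int_0^td_{k+1}(\rho,\tau)^{-2}\,\frac{\mathrm d\tau}{\sqrt\tau}\leq\frac2{\Lambda\,d_{k+1}(\rho,t)}\,,
\]
we get $m_{k+1}\leq C(\ep+1/\Lambda)m_k\leq m_k/4$, which closes the induction. The iterates therefore converge, uniformly on $\{\rho+\Lambda\sqrt t<\rho_0/4\}$, to a solution of $w=w^0+\cT(w)$. With $\rho_1:=\rho_0/8$ and $\Lambda\sqrt T\leq\rho_0/16$, the solution and all the iterates are admissible at $(\rho_1,t)$ for $0<t\leq T$.

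If $\nu=0$ and the layer is regular, we repeat the argument with the norm $\|f\|_\rho+\la\|\nabla f\|_\rho$ in place of $\|f\|_{\rho,\la_t}$, where $\la\in(0,1]$ is a constant such that $\la\|\nabla W_{\rm in}\|_{\rho_0}\leq1$. Only the first line of \eqref{E.nonlinear} is needed, and it holds uniformly in $\la$. Hence, with $T$ still independent of the layer, $\nabla\bh$ and $\nabla U$ belong to $L^\infty((0,T),L^q\cap L^\infty)$ in this case.

\subsection*{Step 3: Back to the fluid equations}
By \eqref{E.adm}, $\Phi(\cdot,t)$ is uniformly bi-Lipschitz. The field $u:=U\circ\Phi^{-1}$ is divergence-free and satisfies the bounds in (i). Let us justify \eqref{E.identity} for our solution.

If $\nu=0$, then $\pd_tw=F(w)$ is bounded in $X_\rho$ for $\rho<\rho_1$. So are $\pd_tU$ and $ZU$, and \eqref{E.identity} holds almost everywhere, with $b\cdot\nabla$ read as $\beta\cdot Z$.

If $\nu>0$, we work on a compact subinterval of $(0,T]$. There $w$, $V$ and $U$ are bounded in $W^{1,q}\cap W^{1,\infty}$, and \eqref{E.system} shows that $w$ is Lipschitz in time with values in $W^{-1,q}$. The same is then true of $G-\Id$. It is also true of $V$ and $U$, since
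\[
\big(1+\PP(G(t)-\Id)\big)(V(t)-V(t'))=W(t)-W(t')-\PP\big((G(t)-G(t'))V(t')\big)
\]
and $\PP(G(t)-\Id)$ is a contraction for the norm dual to $\|f\|_{L^{q'}}+\la_t\|\nabla f\|_{L^{q'}}$. Thus the product rule applies, and \eqref{E.identity} holds in $W^{-1,q}$.

In both cases \eqref{E.system} gives $\PP(A^T\cM)=0$. Let $\xi$ be a divergence-free test field supported in $t>0$. Pairing with the divergence-free field $JA^{-1}(\xi\circ\Phi)$, we get $\iint J\cM\cdot(\xi\circ\Phi)=0$. The Piola identity for the Lipschitz map $(x,t)\mapsto(\Phi,t)$, together with $\Div V=0$, gives $\pd_tJ+\Div(Jb)=0$. Also, $(\pd_t+b\cdot\nabla)(\xi\circ\Phi)=(\pd_t\xi+u\cdot\nabla\xi)\circ\Phi$. Integrating by parts (only along $\pd_t$ and the $Z_j$ if $\nu=0$) and changing variables, we obtain
\[
\iint u\cdot(\pd_t\xi+u\cdot\nabla\xi+\nu\Delta\xi)\dd x\dd t=0\,.
\]
As $t\to0$, the integral equation shows that $\bh\to\bh_{\rm in}$ strongly and $W\to W_{\rm in}$ weakly in $L^q$. Any weak limit of $V$ then solves $\PP(G_{\rm in}V)=W_{\rm in}$, so $u$ attains its initial datum weakly.

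For $\nu>0$, weak solutions in $L^\infty((0,T),L^p)$ with $d<p<\infty$ are unique and coincide with the mild solution, which is smooth for $t>0$; see~\cite{FJR}. This proves (i). For $\nu=0$ and a regular layer, $u$ is bounded in $W^{1,q}\cap W^{1,\infty}$ by Step~2. Such Euler flows are unique, transport their vorticity, and remain smooth if they are so initially~\cite[Chapter~7]{BCD}. By \eqref{E.beta}, $b$ is tangent to the level sets of $n$ near $\Ga$, so
\begin{equation}\label{E.support}
\supp\om(t)\subset\Phi(\{|n|\leq\ep\},t)\,.
\end{equation}

\subsection*{Step 4: Convergence to the vortex sheet}
We mark with a bar the objects constructed for $\ep=\nu=0$, and define $u_\sing:=\bar U\circ\bar\Phi^{-1}$. Let $(\ep,\nu)\neq(0,0)$, fix $t_0\in(0,T]$, and choose $\delta:=\ep+\sqrt{\nu t_0}$. Then $\la_t\leq\delta$ for $t\leq t_0$. The differences $v^k:=w^k-\bar w^k$ satisfy
\begin{align*}
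v^0&=e^{\nu t\Delta}(w_{\rm in}-\bar w_{\rm in})+(e^{\nu t\Delta}-1)\bar w_{\rm in}\,,\\
v^{k+1}&=v^0+\int_0^t(e^{\nu(t-\tau)\Delta}-1)F(\bar w^k)\dd\tau+\nu\cD\big(0,\PP(\pd_j\cS^j+\cR)(w^k)\big)+\cD\big(F(w^k)-F(\bar w^k)\big)\,.
\end{align*}
We estimate them in $Y_\rho$ for $\rho\leq\rho_2:=\rho_1/2$ and $t\leq t_0$. By (d) and (e), $v^0$ and the first integral are $O(\delta)$. By (d), the iterates satisfy $\|\nabla U(\tau)\|_{Y_\rho}+\|\nabla\bh(\tau)\|_{Y_\rho}\lesssim\delta/\la_\tau$ when $\nu>0$. With (a) and \eqref{E.adm}, this gives
\[
\|\cS(\tau)\|_{Y_\rho}\lesssim\delta/\la_\tau\,,\qquad\nu\|\cR(\tau)\|_{Y_\rho}\lesssim\delta\tau^{-1/2}+\nu\,.
\]
By (c), the viscous term is bounded by a constant times $\delta\int_0^t(t-\tau)^{-1/2}\tau^{-1/2}\dd\tau+\delta+\nu t\lesssim\delta$. Finally, when we expand $F(w^k)-F(\bar w^k)$, each product contains one difference. We measure it in $Y_\rho$ and the other factors in $X_\rho$. For any $\rho<\rho_\tau\leq\rho_2$, we obtain
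\[
\|v^{k+1}(t)\|_{Y_\rho}\leq C\delta+C\int_0^t\frac{\|v^k(\tau)\|_{Y_{\rho_\tau}}}{\rho_\tau-\rho}\dd\tau\,.
\]
Let $d_*:=\rho_2-\rho-\Lambda't$, and let $m_k'$ be the supremum of $d_*\|v^k(t)\|_{Y_\rho}$ over $\{d_*>0,\ t\leq t_0\}$. Taking $\rho_\tau:=\rho+\frac12d_*(\rho,\tau)$ and $\Lambda':=8C$ gives $m'_{k+1}\leq C\delta+m'_k/2$. Hence $m_k'\lesssim\delta$ for all $k$. We reduce $T$ so that $\Lambda'T\leq\rho_2/4$ and conclude that
\begin{equation}\label{E.Y}
\|(\bh-\bar\bh)(t_0)\|_{Y_{\rho_2/2}}+\|(U-\bar U)(t_0)\|_{Y_{\rho_2/2}}\lesssim\delta\,.
\end{equation}

We draw two consequences, at time $t_0$. In $\{|\vp|\geq3n_0/2\}$ the $Z_j$ span all directions uniformly. The local embedding $W^{d,1}\subset L^\infty$ then shows that $h-\bar h$ and $U-\bar U$, restricted to $\{|\vp|\geq2n_0\}$, are $O(\delta)$ in $\ell^2L^\infty$. The fields $\pd_i\vp Z_j-\pd_j\vp Z_i$ span the tangent spaces of the leaves $\{\vp=l\}$, $|l|\leq2n_0$. Since \eqref{E.Y} includes $\nabla(h-\bar h)$, the trace of $h-\bar h$ on each leaf is $O(\delta)$ in $W^{d-1,1}\subset L^\infty$. As $U$ and $\bar U$ are bounded, it follows that
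\begin{equation}\label{E.hU}
\|h-\bar h\|_{\ell^2L^\infty}+\|U-\bar U\|_{\ell^2L^1}+\|U-\bar U\|_{L^2}^2\lesssim\delta\,.
\end{equation}
Together with \eqref{E.support}, this proves (ii), with $\Ga_t:=\bar\Phi(\Ga,t)$.

Next we identify $u_\sing$. Let $\vartheta$ be a smooth nondecreasing function that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. The choice $a=(\one_{n>0}-\vartheta(n/\ep))\pi^*\alpha$, $\eta=0$ gives regular layers. By \eqref{E.Y} and \eqref{E.hU}, their Euler flows converge to $u_\sing$ in distributions, so $u_\sing$ is irrotational outside $\Ga_t$ by (ii). The functions $\bar h$ and $\bar V\cdot\nabla\vp$ belong to $X_{\rho_1}$, and they are Lipschitz (the latter by~\eqref{E.key}). Their restrictions to $\Ga$ are therefore analytic. This means that $\Ga_t$ and the normal trace of $u_\sing$ on it are analytic, uniformly in $t$.

Locally on each side of $\Ga_t$, $u_\sing$ is thus the gradient of a harmonic function with analytic Neumann data. Such a function is analytic up to the boundary~\cite[Chapter~6]{Morrey}. In particular, $\nabla u_\sing$ is uniformly bounded outside $\Ga_t$. The equation $\pd_t\bar w=F(\bar w)$ shows that $\bar w$ is smooth in time with values in $X_\rho$ for $\rho<\rho_1$. Hence $u_\sing$ is a classical vortex sheet. For $d=2$, such a sheet is a weak Euler flow if and only if it moves by the Birkhoff--Rott equation~\cite{LNS}, whose analytic solution is unique~\cite{SSBF}.

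To prove (iii), we write $(u-u_\sing)\circ\Phi=(U-\bar U)+(u_\sing\circ\bar\Phi-u_\sing\circ\Phi)$. By \eqref{E.hU}, the segment from $\Phi(x)$ to $\bar\Phi(x)$ can only meet $\Ga_{t_0}$ if $|n(x)|\leq C\delta$. Thus
\[
|u_\sing\circ\bar\Phi-u_\sing\circ\Phi|\lesssim|h-\bar h|+\one_{|n|\leq C\delta}\,,
\]
and (iii) at time $t_0$ follows from \eqref{E.hU}. The case $t=0$ follows by letting $t_0\to0$.

Finally, let $\alpha\not\equiv0$. Since $\bar U$ is Lipschitz in time with values in $L^\infty$, we can reduce $T$ so that $u_\sing$ jumps by at least some $c>0$ across a piece of $\Ga_t$ of area at least $c$. Consider the normal segments of length $c'\sqrt{\nu t}$ centered on this piece. If $c'$ is small, $u$ varies by at most $c/8$ on each segment by (i), and $u_\sing$ varies by at most $c/8$ on each half. Hence $|u-u_\sing|\geq c/8$ on at least one half of each segment. This proves (iv) and completes the proof of Theorem~\ref{T.main}.\qed

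\section{Proof of the long-time desingularization}\label{S.proof2}

In this section we prove Theorem~\ref{T.long}. By a diagonal argument, it suffices to work on a fixed interval $[0,T]$ with $T<T_*$, and we may assume that $\varpi\not\equiv0$. Constants now depend on $\ga$, $\varpi$ and $T$, and $N$ is a large integer. We identify $\R^2$ with $\C$, so that $\overline{K(z)}=1/(2\pi iz)$.

\subsection*{Step 1: Approximate point vortex motions}
Let
\[
\cB_N[z](s):=\frac1{2\pi iN}\sum_{k=1}^{N-1}\frac{\varpi(s+k/N)}{z(s)-z(s+k/N)}\,,\qquad L_z\zeta:=\pd_t\zeta-\overline{\cB_N'[z]\zeta}\,.
\]
On the grid $\T_N:=\{j/N\}\subset\T$, the equation $\pd_tz=\overline{\cB_N[z]}$ is the point vortex system with circulations $\varpi(j/N)/N$, and $L_z$ is its linearization. Although solutions of $L_\ga\zeta=0$ may grow at a rate of order $N$, we have the following result, which is proved in Section~\ref{S.vortex}.

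\begin{proposition}\label{P.inverse}
{\rm(a)} For each $m\geq1$, $L_\ga$ has a real-linear right inverse from $C([0,T],H^m(\T))$ to $C([0,T],H^{m-1}(\T))$ that is bounded uniformly in $N$.

{\rm(b)} If $z-\ga=O(1/N)$ in $C([0,T],C^1(\T))$, then $L_z$, acting on functions on $\T_N$, has a real-linear right inverse $\cG$ whose norm on $C([0,T],\ell^\infty(\T_N))$ is $O(N^2)$.
\end{proposition}

Since $\sum_k\cot(\pi k/N)=0$, we can write $2\pi i\,\cB_N[z](s)=N^{-1}\sum_{k=1}^{N-1}\Theta[z](s,k/N)$, where
\[
\Theta[z](s,\sigma):=\frac{\varpi(s+\sigma)}{z(s)-z(s+\sigma)}+\frac{\varpi(s)}{\pd_sz(s)}\,\pi\cot(\pi\sigma)\,.
\]
The singularities at $\sigma=0$ cancel, and $z\mapsto\Theta[z]$ is a smooth map from a neighborhood of the curves $\ga(\cdot,t)$ in $C^{m+2}(\T)$ into $C^m(\T^2)$. Hence the first two derivatives of $\cB_N:C^{m+2}\to C^m$ are bounded there, uniformly in $N$. Moreover, \eqref{E.BR} reads $2\pi i\,\pd_t\bar\ga=\int_\T\Theta[\ga]\dd\sigma$. Comparing the integral with its Riemann sum, we see that $\pd_t\ga-\overline{\cB_N[\ga]}=O(1/N)$ in every $C^m$.

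Starting from $z_0:=\ga$, we set $r_k:=\pd_tz_k-\overline{\cB_N[z_k]}$ and $z_{k+1}:=z_k+\zeta_k$, where $\zeta_k$ is the solution of $L_\ga\zeta_k=-r_k$ given by Proposition~\ref{P.inverse}(a). Then
\[
\overline{r_{k+1}}=-\big(\cB_N[z_k+\zeta_k]-\cB_N[z_k]-\cB_N'[\ga]\zeta_k\big)\,.
\]
Suppose that $r_k=O(N^{-k-1})$ and $z_k-\ga=O(1/N)$ in $H^m$. Then $\zeta_k=O(N^{-k-1})$ in $H^{m-1}\subset C^{m-2}$, and so $r_{k+1}=O(N^{-k-2})$ in $H^{m-4}$. Starting with $m=50$, we find that $z:=z_9$ satisfies, uniformly on $[0,T]$,
\begin{equation}\label{E.approx}
\|z-\ga\|_{C^1}\lesssim N^{-1}\,,\qquad\big\|\pd_tz-\overline{\cB_N[z]}\big\|_{L^\infty}\lesssim N^{-10}\,.
\end{equation}

\subsection*{Step 2: Choice of the initial vortices}
We choose circulations $\varpi_1,\dots,\varpi_N$, positive if $\varpi\geq0$, with
\[
|\varpi_j-\varpi(j/N)/N|\leq N^{-20}\,,\qquad N^{-22}\leq|\varpi_j|\leq1\,,\qquad\sum_j\varpi_j=\int_\T\varpi\dd s\,.
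\]
To do so, replace the values $\varpi(j/N)/N$ that are too small by $N^{-22}$, and then correct the largest one. This is possible because the trapezoidal rule is accurate to all orders for smooth periodic functions. Let
\[
r:=e^{-N^{1/2}}\,,\qquad R:=e^{-N^{1/4}}\,.
\]
Given points $X_j^0$, consider the Yudovich solution $\om=\sum_j\varpi_j\varrho_j$ of the Euler equations, where $\varrho_j$ is transported by the flow and starts as $(\pi r^2)^{-1}\one_{B_r(X_j^0)}$. Let $X_j(t):=\int x\varrho_j\dd x$. The next result is also proved in Section~\ref{S.vortex}.

\begin{proposition}\label{P.confinement}
Let $N$ be large and $t_*\leq T$. If $|X_j-X_k|\geq N^{-2}$ on $[0,t_*]$ for all $j\neq k$, then $\supp\varrho_j(t)\subset B_R(X_j(t))$ for all $j$ and all $t\leq t_*$.
\end{proposition}

We will use the standard stability of Yudovich solutions, which follows from compactness and uniqueness~\cite[Chapter~8]{MB}. If initial vorticities converge in $L^1$, with uniformly bounded size and support, then the velocities and the flows converge uniformly on $[0,T]$.

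For $\xi\in\C^N$ with $|\xi|_\infty\leq N^{-6}$, take $X_j^0:=z(j/N,0)+\xi_j$ and define
\[
\zeta_j(t;\xi):=X_j(t)-z(j/N,t)\,,\qquad f(\cdot\,;\xi):=L_z\zeta(\cdot\,;\xi)\,.
\]
Since $\dot X_j=\int u\varrho_j\dd x$, the map $\xi\mapsto f(\cdot\,;\xi)\in C([0,T],\C^N)$ is continuous. Let $\Pi$ be the componentwise projection of $\C^N$ onto $\{|\cdot|_\infty\leq N^{-9}\}$. The function $\tilde\zeta:=\cG\Pi f$ is $O(N^{-7})$ on $[0,T]$. By Brouwer's theorem, we can choose $\xi$ so that $\tilde\zeta(0;\xi)=\xi$.

For this $\xi$, let $[0,t_*]\subset[0,T]$ be the largest interval on which $|\zeta|_\infty\leq N^{-6}$. On this interval $|X_j-X_k|\gtrsim|j-k|/N$, where $|j-k|$ is the distance modulo $N$. A vortex does not move its own center of mass, so Proposition~\ref{P.confinement} gives
\[
\dot X_j=\sum_{k\neq j}\varpi_k\iint K(x-x')\varrho_j(x)\varrho_k(x')\dd x\dd x'=\overline{\cB_N[z+\zeta]}(j/N)+O(N^{-17})\,.
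\]
By Taylor's formula, $|\cB_N[z+\zeta]-\cB_N[z]-\cB_N'[z]\zeta|\lesssim N^2|\zeta|_\infty^2$. With \eqref{E.approx}, we get $|f|_\infty\lesssim N^{-10}$, so $\Pi f=f$ on $[0,t_*]$. Thus $\zeta$ and $\tilde\zeta$ solve the same linear ODE on $[0,t_*]$ with the same datum, and $\zeta=\tilde\zeta=O(N^{-7})$ there. It follows that $t_*=T$. The resulting Euler vorticity $\om_N$ satisfies
\begin{equation}\label{E.beads}
\supp\varrho_j(t)\subset B_{N^{-5}}\big(z(j/N,t)\big)\qquad\text{for all }j\text{ and all }t\in[0,T]\,.
\end{equation}

\subsection*{Step 3: Strong convergence}
By \eqref{E.approx} and \eqref{E.beads}, the measure $\om_N-\om_\sing$ has bounded support and zero mass, and it is $O(1/N)$ when tested against $1$-Lipschitz functions. For small $\sigma>0$, let $K_\sigma$ be the product of $K$ and a smooth cutoff that is supported in $B_\sigma(0)$ and equals $1$ near the origin. Then
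\[
|(K-K_\sigma)*(\om_N-\om_\sing)|\leq C_\sigma N^{-1}(1+|x|)^{-2}\,.
\]
For any measure $\mu$, expanding the square gives
\[
\|K_\sigma*\mu\|_{L^2}^2\lesssim\iint\log_+\frac{4\sigma}{|x-x'|}\dd|\mu|(x)\dd|\mu|(x')\,.
\]
For $\mu=\om_\sing$, this is $O(\sigma)$. For $\mu=\om_N$, we use \eqref{E.beads} and $\varrho_j\leq r^{-2}$ to bound it by a constant times
\[
\sum_j\varpi_j^2\log\frac1r+\frac1{N^2}\sum_{j\neq k}\log_+\frac{C\sigma N}{|j-k|}\lesssim N^{-1/2}+\sigma\,.
\]
Letting $N\to\infty$ and then $\sigma\to0$, we get $\|K*\om_N-u_\sing\|_{L^2}\to0$ uniformly on $[0,T]$.

For each $N$, we now mollify $\om_N(0)$ with a nonnegative compactly supported kernel. By stability, and since the difference of the velocities is uniformly $O(|x|^{-2})$, a fine enough mollification changes the velocity by at most $1/N$ in $C([0,T],L^2)$ and enlarges the support by at most $1/N$. Finally, for a fixed datum in $C^\infty_c$, the Navier--Stokes velocity converges to the Euler velocity in $C([0,T],L^2)$ as $\nu\to0$~\cite[Section~3.1]{MB}. This determines $\nu_N$ and proves (i) and (ii). Part (iii) follows from the choice of the $\varpi_j$.\qed

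\section{Geometric estimates}\label{S.geo}

\begin{proof}[Proof of Lemma~\ref{L.phi}]
Let $\mathbb S:=\R^d\cup\{\infty\}$. By Cartan's Theorem~B~\cite{Cartan}, the first cohomology group of the sheaf of real analytic functions on $\mathbb S$ vanishes. Applying this to the cover $\{U_\Ga,\mathbb S\setminus\Ga\}$, we write $\log|n|=f_1-f_0$ on $U_\Ga\setminus\Ga$, with $f_0$ analytic on $U_\Ga$ and $f_1$ analytic on $\mathbb S\setminus\Ga$. Then $ne^{f_0}$ and $\operatorname{sign}(n)e^{f_1}$ define an analytic function $\vp_0$ on $\mathbb S$ that vanishes only on $\Ga$. After multiplying it by a small constant, $0<\pd_n\vp_0<1$ near $\Ga$.

For small $n_0$ and $|l|\leq3n_0$, the level set $\{\vp_0=l\}$ is a normal graph $n=g(y,l)$, $y\in\Ga$. Here $g$ is analytic, $g(y,0)=0$ and $\pd_lg>1$. Let $\chi_1\in C^{10}(\R)$ be even, equal to $0$ on $[0,n_0/2]$, equal to $1$ on $[n_0,\infty)$, and an increasing polynomial in between. The function $\tilde g:=l+\chi_1(l)(g-l)$ satisfies $\pd_l\tilde g\geq1$, because $\chi_1'(l)(g-l)\geq0$. We define $\vp$ by $n=\tilde g(\pi,\vp)$ on $\{|\vp_0|\leq n_0\}$, and by $\vp:=\vp_0$ elsewhere.
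\end{proof}

We call the hypersurfaces $|\vp|=n_0/4,\,n_0/2,\,n_0$ interfaces, and write $\langle x\rangle:=1+|x|$. A \emph{coefficient} is a continuous function $c$ for which there are $r,C>0$ with the following property: the germ of $c$ at any point $x$ off the interfaces extends holomorphically to the complex ball of radius $r\langle x\rangle$ around $x$, and is bounded by $C$ there. By Lemma~\ref{L.phi}, $\vp$, $\bN$ and their derivatives of order at most $8$ are coefficients.

The fields $Z_j$ are tangent to the interfaces, so they map coefficients to coefficients. Cauchy's estimates on $|I|+2$ nested balls give
\begin{equation}\label{E.coef}
\|Z^Ic\|_*\leq C^{|I|+1}|I|!\,,\qquad\text{where}\quad\|c\|_*:=\|c\|_{L^\infty}+\big\|\langle x\rangle(|\nabla c|+|Z\nabla c|)\big\|_{L^\infty}\,.
\end{equation}

\begin{lemma}\label{L.Lie}
Let $L_j=Z_j+c_j$ and $L'_j=Z_j+c_j'$, where $c_j,c'_j$ are square matrices of coefficients. Then
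\[
L^If=L'^If+\sum_{I'\neq\emptyset}C_{I'}L'^{I''}f\,,\qquad\|C_{I'}\|_*\leq C^{|I'|}|I'|!\,,
\]
where the sum runs over the splittings of $I$ into two complementary subwords $I'$ and $I''$.
\end{lemma}

\begin{proof}
For a matrix $c$, we have $L_j(cf)=(Z_jc+c_jc-cc'_j)f+cL'_jf$. The formula follows by induction, with $C_\emptyset:=\Id$ and $C_{jI'}:=Z_jC_{I'}+c_jC_{I'}-C_{I'}c'_j$. The bound is proved in the same way as~\eqref{E.coef}.
\end{proof}

We will apply this lemma to the $Z_j$ themselves and to the Lie derivatives of scalar densities $g$, vector densities $f$ and 1-forms $v$:
\[
L_jg:=Z_jg+(\Div Z_j)g\,,\quad L_jf:=Z_jf-(f\cdot\nabla)Z_j+(\Div Z_j)f\,,\quad L'_jv:=Z_jv+(DZ_j)^Tv\,.
\]
They satisfy
\begin{equation}\label{E.commute}
L_j\Div f=\Div L_jf\,,\qquad L'_j\nabla p=\nabla Z_jp\,.
\end{equation}

\section{Kernel estimates}\label{S.kernel}

In this section we prove Proposition~\ref{P.spaces} and Lemma~\ref{L.heat}.

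\subsection{Tangential H\"older spaces}
Let $B$ be either $B_0:=\ell^qL^\infty$ or $B_1:=\ell^2L^1$. Convolution with an $L^1$ function is bounded on $B$, and so is composition with the flows $e^{\tau Z_j}$, $|\tau|\leq1$. We define
\[
\|f\|_{B^\sharp}:=\|f\|_B+\max_j\sup_{0<\tau\leq1}\tau^{-1/2}\|f\circ e^{\tau Z_j}-f\|_B\lesssim\|f\|_B+\|Zf\|_B\,.
\]
Since $B_0\subset L^\infty$, $q\leq4$ and $\frac1q+\frac1{d+2}=\frac12$, H\"older's inequality gives the continuous inclusions
\begin{equation}\label{E.products}
B_0^\sharp\cdot B^\sharp\subset B^\sharp\,,\qquad B_0^\sharp\cdot B_0^\sharp\subset B_1^\sharp\,,\qquad\langle x\rangle^{-1}B_0\subset B_1\,.
\end{equation}

\begin{lemma}\label{L.base}
The operator $\nabla^2\Delta^{-1}$ is bounded on $B^\sharp$. So are $\mu(\mu-\Delta)^{-1}$ and $|\mu|^{1/2}\nabla(\mu-\Delta)^{-1}$, uniformly for $\mu\neq0$ with $|\arg\mu|\leq3\pi/4$.
\end{lemma}

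\begin{proof}
Let $\|f\|_{B^\sharp}=1$ and fix $j$. The averages $f_\tau:=\tau^{-1}\int_0^\tau f\circ e^{\sigma Z_j}\dd\sigma$ satisfy
\begin{equation}\label{E.average}
\|f-f_\tau\|_B\lesssim\tau^{1/2}\,,\qquad\|Z_jf_\tau\|_B\leq\tau^{-1/2}\,.
\end{equation}
The kernels $k$ of the last two operators satisfy $\int(|k|+|x||\nabla k|)\dd x\lesssim1$, by scaling. The commutator of $Z_j$ and the convolution with $k$ has the kernel
\[
(Z_j(x)-Z_j(y))\cdot\nabla k(x-y)+\Div Z_j(y)\,k(x-y)\,,
\]
so it is bounded on $B$. Hence $\|k*(f-f_\tau)\|_B\lesssim\tau^{1/2}$ and $\|Z_j(k*f_\tau)\|_B\lesssim\tau^{-1/2}$. The increment of $k*f$ along $e^{\tau Z_j}$ is therefore $O(\tau^{1/2})$ in $B$, as claimed.

Now let $\Delta_m$, $m\geq-1$, be the Littlewood--Paley projections. Write $Z_jg=\Div(gZ_j)-g\Div Z_j$ for $g=f-f_\tau$, and take $\tau=2^{-m}$ in \eqref{E.average}. We get
\begin{equation}\label{E.LP}
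\|\Delta_mZ_jf\|_B\lesssim2^{m/2}\|f\|_{B^\sharp}\,,\qquad m\geq0\,.
\end{equation}
Let $\zeta_j:=\xi_j-\pd_j\vp\,\bN\cdot\xi$ be the symbol of $Z_j$. Since $\bN$ is parallel to $\nabla\vp$, the function $c:=\bN_i\pd_j\vp$ satisfies
\[
\xi_i\xi_j-c|\xi|^2=\xi_i\zeta_j+(\xi_j-\zeta_j)\zeta_i-c\,\xi\cdot\zeta\,.
\]
Thus $\pd_i\pd_jf-\Delta(cf)$ is a sum of terms $\pd_kZ_l(c'f)$, $\pd_k(c'f)$ and $c'f$, with coefficients $c'$. By \eqref{E.LP}, the function $g:=\pd_i\pd_j\Delta^{-1}f-cf$ satisfies $\|\Delta_mg\|_B\lesssim2^{-m/2}$ for $m\geq0$. This also holds for $m=-1$: convolution with a Schwartz function maps $\ell^pL^1$ to $L^p$ and $L^p$ to $\ell^pL^\infty$, and $\pd_i\pd_j\Delta^{-1}$ is bounded on $L^p$ for $p=2,q$. Therefore $\|g\|_B\lesssim1$ and
\[
\|g\circ e^{\tau Z_l}-g\|_B\lesssim\sum_m\min(1,2^m\tau)\,2^{-m/2}\lesssim\tau^{1/2}\,.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{P.spaces}}
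Let $S_\delta:=(1-\delta^2\Delta)^{-1}$. We define $Y:=B_1^\sharp$ and
\[
\|f\|_X:=\|f\|_{B_0^\sharp}+\{f\}\,,\qquad\{f\}:=\delta^{-1}\|f-S_\delta f\|_Y+\|\nabla S_\delta f\|_Y\,.
\]
The operators in Lemma~\ref{L.base} commute with $S_\delta$ and $\nabla$, so they are bounded on $X$ as well as on $Y$. Since $1-S_\delta=-\delta^2\Div S_\delta\nabla$, the same lemma shows that
\begin{equation}\label{E.split}
\{f\}\lesssim\delta^{-1}\|f-\tilde f\|_Y+\|\nabla\tilde f\|_Y\qquad\text{for any }\tilde f\,.
\end{equation}

\emph{Proof of {\rm(a)} and {\rm(b)}.} We apply \eqref{E.split} to $fg$ with the approximation $S_\delta f\,S_\delta g$, and to $cf$ with the approximation $cS_\delta f$. By \eqref{E.products}, $X$ is an algebra and $\|cf\|_E\lesssim\|c\|_*\|f\|_E$. Now (a) follows from \eqref{E.coef} and the Leibniz rule $Z^I(fg)=\sum Z^{I'}f\,Z^{I''}g$, if $\rho_0$ is small. Indeed, each pair of words $(I',I'')$ arises from exactly $\binom{|I'|+|I''|}{|I'|}$ splittings. Part (b) holds because $\rho\mapsto\|f\|_{E_\rho}$ is convex, with derivative $\sum_j\|Z_jf\|_{E_\rho}$.

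\emph{Proof of {\rm(c)}.} The same counting shows that, for any numbers $P_I\geq0$ and any $m$,
\begin{equation}\label{E.absorb}
\sum_{|I|\leq m}\frac{\rho^{|I|}}{|I|!}\sum_{I'\neq\emptyset}C^{|I'|}|I'|!\,P_{I''}\lesssim\rho\sum_{|I|<m}\frac{\rho^{|I|}}{|I|!}P_I\,.
\end{equation}
In particular, by Lemma~\ref{L.Lie}, replacing $Z^I$ by $L^I$ or $L'^I$ gives an equivalent norm on $E_\rho$.

Let $f\in E_\rho$ be a vector field and $v:=\nabla\Delta^{-1}\Div f$. By \eqref{E.commute}, $L'^Iv$ is curl-free and $L^I(f-v)$ is divergence-free. By induction on $|I|$, it follows that $L'^Iv\in E$ and
\[
L'^Iv=\nabla\Delta^{-1}\Div\Big(L^If-\sum_{I'\neq\emptyset}C_{I'}L'^{I''}v\Big)\,.
\]
Indeed, the difference of the two sides is harmonic and its mollifications are in $L^q$, so it vanishes. We take norms, sum over $|I|\leq m$, and absorb the last term by \eqref{E.absorb}. Letting $m\to\infty$, we see that $\nabla^2\Delta^{-1}$ is bounded on $E_\rho$.

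Next let $p:=(\mu-\Delta)^{-1}g$, with $\mu$ as in Lemma~\ref{L.base}. Applying $L^I$ to $\mu p-\Div\nabla p=g$ gives
\[
(\mu-\Delta)Z^Ip=L^Ig-\mu\sum_{I'\neq\emptyset}\tilde C_{I'}Z^{I''}p+\Div\sum_{I'\neq\emptyset}C_{I'}\nabla Z^{I''}p\,,
\]
with $\tilde C_{I'}$ and $C_{I'}$ given by Lemma~\ref{L.Lie}. The operator $\nabla(\mu-\Delta)^{-1}\Div=(\mu(\mu-\Delta)^{-1}-1)\nabla\Delta^{-1}\Div$ is bounded on $E$. Hence the numbers $P_I:=|\mu|\|Z^Ip\|_E+|\mu|^{1/2}\|\nabla Z^Ip\|_E$ satisfy
\[
P_I\lesssim\|L^Ig\|_E+\sum_{I'\neq\emptyset}C^{|I'|}|I'|!\,P_{I''}\,.
\]
By \eqref{E.absorb}, $|\mu|\|p\|_{E_\rho}+|\mu|^{1/2}\|\nabla p\|_{E_\rho}\lesssim\|g\|_{E_\rho}$. The bounds for the heat semigroup follow from the formula $e^{\tau\Delta}=\frac1{2\pi i}\int e^{\tau\mu}(\mu-\Delta)^{-1}\dd\mu$, where the contour is the boundary of $\{|\mu|>1/\tau,\ |\arg\mu|<3\pi/4\}$.

\emph{Proof of {\rm(d)}.} If $g=r\Div v$ with $r\leq\delta$, then $g=(g-S_\delta g)+r\Div S_\delta v$, so $\|g\|_Y\lesssim\delta(\|g\|_X+\|v\|_X)$. Applying this to $L^Ig=r\Div L^Iv$ and summing, we get
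\[
\|g\|_{Y_\rho}\lesssim\delta(\|g\|_\rho+\|v\|_\rho)\,.
\]
The first estimate is the case where $v$ is $f$ times a coordinate vector. The second is the case $v=r^{-1}\int_0^{r^2}\nabla e^{\tau\Delta}f\dd\tau$, by (c).

\emph{Proof of {\rm(e)}.} We take $\rho_0$ small in terms of $M$. The functions $Z^Ia$ are supported in a set of measure $O(\ep)$, so $\|a\|_{Y_{\rho_0}}\lesssim\ep$. By \eqref{E.split} with $\tilde f=0$, $\|a\|_{\rho_0}\lesssim1$. Since $\nabla(\eta\circ\pi)=Z(\eta\circ\pi)$, Lemma~\ref{L.Lie} shows that $\|\nabla^kZ^Ih_{\rm in}\|_{L^\infty}\leq\ep C^{|I|+1}|I|!$ for $k\leq3$. The bounds for $\bh_{\rm in}$ follow from \eqref{E.split} with $\tilde f=f$.

It remains to bound $u^0_\sing$. Let $a':=-\one_{n>0}\,c$, where $c:=\chi_0(n)\pi^*\alpha$ is a compactly supported coefficient. We have $Z^Ia'=-\one_{n>0}Z^Ic$, and we approximate this function by $-\vartheta(n/\delta)Z^Ic$, with $\vartheta$ as in Section~\ref{S.proof1}. Then \eqref{E.split} gives $\|a'\|_{\rho_0}\lesssim1$. Moreover, $\mathrm da'=\om^0_\sing+\om'$, where $\om'$ is a closed 2-form whose entries are compactly supported coefficients. Thus $u^0_\sing=\PP a'-u'$, where $u'=O(\langle x\rangle^{1-d})$ is the Biot--Savart field of $\om'$. We have $u'\in B_0$, and $\nabla u'$ is bounded in $X_{\rho_0}\cap Y_{\rho_0}$ by (c). Hence $\|u'\|_X\lesssim1$ and
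\[
\|u'\|_{\rho_0}\leq\|u'\|_X+\sum_j\|Z_ju'\|_{\rho_0}\lesssim1\,.
\]
Finally, for a regular layer, $\mathrm dW_{\rm in}\in X_{\rho_0}$ by the argument used for $a$, so $\nabla W_{\rm in}\in X_{\rho_0}$ by (c).\qed

\subsection{Proof of Lemma~\ref{L.heat}}
We drop the subscript $\rho$. Since $\mathcal K(r,f)\leq\|f\|$, a near minimizer $\tilde f$ in the definition of $\mathcal K(r,f)$ satisfies $\|\tilde f\|\lesssim\|f\|$. Using $\tilde f\tilde g$ and $c\tilde f$ as competitors, we get
\[
\mathcal K(r,fg)\lesssim\|f\|\,\mathcal K(r,g)+\|g\|\,\mathcal K(r,f)\,,\qquad\mathcal K(r,cf)\lesssim\mathcal K(r,f)+r\|f\|\,.
\]
This gives the algebra and multiplier properties. Properties (b) and (c) carry over because $[\nabla,Z_j]=(DZ_j)^T\nabla$ and because Fourier multipliers commute with $\nabla$.

By (c), $\mathcal K(r,e^{\sigma\Delta}f)\lesssim\min(1,r/\sqrt\sigma)\|f\|$. Hence
\[
\|e^{\sigma\Delta}f\|_{\rho,\la}\lesssim(\la^2/\sigma)^{3/4}\|f\|\qquad\text{for }0<\sigma\leq\la^2\,.
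\]
This proves the bound for $e^{\nu t\Delta}$ and, after integration, \eqref{E.D2}. It also gives $\|e^{\nu(t-\tau)\Delta}f\|_{\rho,\la_t}\lesssim\|f\|_{\rho,\la_\tau}$ for $\tau\leq t/2$. For $\tau\geq t/2$ this inequality holds because the two norms are equivalent. Thus \eqref{E.D1} follows.

To prove \eqref{E.D3}, we use $\sigma=\nu\tau$ as the time variable, set $s:=\la_t^2$, and normalize the right-hand side to be~$1$. Then $\|f(\sigma)\|\leq\sigma^{-1/2}$, and $\mathcal K(r,f(\sigma))\leq r^{1/2}\sigma^{-3/4}$ for all $r>0$. For $k\geq1$, (c) gives
\[
\|\nabla^ke^{(s-\sigma)\Delta}f(\sigma)\|\lesssim(s-\sigma)^{-k/2}\,\mathcal K(\sqrt{s-\sigma},f(\sigma))\leq(s-\sigma)^{1/4-k/2}\sigma^{-3/4}\,.
\]
For $v:=\int_0^s\nabla e^{(s-\sigma)\Delta}f\dd\sigma$, the cases $k=1,2$ yield $\|v\|+\sqrt s\,\|\nabla v\|\lesssim1$. For $r\leq\sqrt s$, we split the integral at $s-r^2/2$ and use the cases $k=2,3$:
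\[
\mathcal K(r,\nabla v)\lesssim\int_{s-r^2/2}^s(s-\sigma)^{-3/4}\sigma^{-3/4}\dd\sigma+r\int_0^{s-r^2/2}(s-\sigma)^{-5/4}\sigma^{-3/4}\dd\sigma\lesssim r^{1/2}s^{-3/4}\,.
\]
This is \eqref{E.D3}.\qed

\section{Point vortex estimates}\label{S.vortex}

\begin{proof}[Proof of Proposition~\ref{P.inverse}]
There are smooth functions $c_1,c_2$, also depending on $t$, such that
\[
\frac{\varpi(s+\sigma)}{(\ga(s)-\ga(s+\sigma))^2}=\frac{\varpi(s)}{\pd_s\ga(s)^2}\,\frac{\pi^2}{\sin^2(\pi\sigma)}+c_1(s)\cot(\pi\sigma)+c_2(s,\sigma)\,.
\]
To obtain $\cB_N'[\ga]\zeta$, we multiply this by $\frac i{2\pi N}(\zeta(s)-\zeta(s+\sigma))$ and sum over $\sigma\in\T_N\setminus\{0\}$. For integers $0<\xi<N$, one has the elementary identities
\[
\sum_{k=1}^{N-1}\frac{\sin^2(\pi\xi k/N)}{\sin^2(\pi k/N)}=\xi(N-\xi)\,,\qquad\sum_{k=1}^{N-1}\cot\frac{\pi k}N\,\sin\frac{2\pi\xi k}N=N-2\xi\,.
\]
Write $O(1)$ for operators that are bounded uniformly in $N$ and $t$, on each $H^m(\T)$ and on $\ell^2(\T_N)$. We have shown that
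\[
\cB'_N[\ga]=aP+O(1)\,,\qquad a:=\frac{i\varpi}{2\pi(\pd_s\ga)^2}\,,
\]
where $P$ is the Fourier multiplier whose $N$-periodic symbol equals $2\pi^2\xi(1-\xi/N)$ for $0\leq\xi\leq N$. This symbol is real, even, uniformly Lipschitz, and bounded by $2\pi^2\min(|\xi|,N)$. Expanding a smooth function $c$ in Fourier series, we see that $[P,c]=O(1)$ and that $\langle D\rangle^mcP\langle D\rangle^{-m}=cP+O(1)$, where $\langle D\rangle:=(1-\pd_s^2)^{1/2}$. In case (b), the kernel of $\cB_N'[z]-\cB_N'[\ga]$ is $O(k^{-2})$ at $\sigma=k/N$, $0<|k|\leq N/2$, so this difference is bounded on $\ell^2(\T_N)$.

After conjugating by $\langle D\rangle^m$ in case (a), in both cases we must therefore invert an operator
\[
L=\pd_t-S(t)+O(1)\,,\qquad S\zeta:=\tfrac12\,\overline{(aP+Pa)\zeta}\,,
\]
on $\mathcal H=L^2(\T)$ or $\ell^2(\T_N)$. We regard $\mathcal H$ as a real Hilbert space. Since the symbol of $P$ is even, $S$ is symmetric. Since $\varpi$ does not depend on time, $\pd_ta=ca$ with $c:=-2\pd_t\pd_s\ga/\pd_s\ga$. Hence $\pd_tS=\bar cS+O(1)$, and
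\begin{equation}\label{E.Sdot}
\|(\pd_tS)\zeta\|\lesssim\|S\zeta\|+\|\zeta\|\,.
\end{equation}
Note that this holds even if $\varpi$ has zeros.

Let $f\in C^1_c((0,T),\mathcal H)$, $\phi(t):=e^{kt}$ and $g:=e^\phi f$. Then $e^\phi(\pd_t+S)f=\pd_tg+(S-\phi')g$. We expand the square, integrate the cross term by parts, and use \eqref{E.Sdot} and Young's inequality:
\begin{align*}
\int_0^Te^{2\phi}\|(\pd_t+S)f\|^2\dd t&\geq\int_0^T\Big(\|(S-\phi')g\|^2+\phi''\|g\|^2-\langle(\pd_tS)g,g\rangle\Big)\dd t\\
&\geq\int_0^T(\phi''-C\phi'-C)\|g\|^2\dd t\geq\frac{k^2}2\int_0^Te^{2\phi}\|f\|^2\dd t\,.
\end{align*}
Here $k$ is large, but independent of $N$. Increasing $k$ to absorb the bounded part of $L$, we conclude that the formal adjoint satisfies $\|f\|\lesssim\|L^*f\|$ in $L^2((0,T),\mathcal H)$.

Given $v\in L^2((0,T),\mathcal H)$, the functional $L^*f\mapsto\langle v,f\rangle$ is thus bounded. It is represented by a unique $\zeta$ in the closure of the range of $L^*$. This $\zeta$ depends linearly on $v$, solves $L\zeta=v$, and satisfies $\|\zeta\|\lesssim\|v\|$. The equation then bounds $\pd_t\zeta$, with the loss of one derivative in case (a) and of a factor $N$ in case (b). This gives the bounds that are uniform in time. In case (b), passing from $\ell^2$ to $\ell^\infty$ costs a further factor $N^{1/2}$.
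\end{proof}

The last proof uses two ideas from~\cite{Meyer}. The energy defect controls the spreading of a vortex, and the stream function in the moving frame is almost conserved along trajectories. We give a complete argument because we need to track the dependence on the number of vortices.

\begin{proof}[Proof of Proposition~\ref{P.confinement}]
By continuity, it suffices to assume that every $\varrho_j$ is supported in the closed disk of radius $R$ around $X_j$ on $[0,t_1]$, $t_1\leq t_*$, and to improve the radius to $R/2$. We write $Q$ for any fixed power of $N$. Note that $QR\to0$, and that $r/R^k\to0$ for every $k$.

Fix $j$, use the coordinate $y:=x-X_j(t)$, and write $\varrho:=\varrho_j$. Let $\Psi(y,t)$ be the stream function of the other vortices, minus its first order Taylor polynomial at $y=0$. Then $\varrho$ is transported by
\[
v=\varpi_jK*\varrho+\nabla^\perp\Psi+v_0(t)\,,\qquad v_0:=-\int\nabla^\perp\Psi\,\varrho\dd y\,.
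\]
For a smooth function $f$, the self-interaction contributes
\[
\frac{\varpi_k}2\iint(\nabla f(x)-\nabla f(x'))\cdot K(x-x')\varrho_k(x)\varrho_k(x')\dd x\dd x'
\]
to $\frac{\mathrm d}{\mathrm dt}\int f\varrho_k$. This derivative is therefore at most $Q\|f\|_{C^2(B_R(X_k))}$. Since $|\dot X_j|\leq Q$, we get $|\nabla^2\Psi|+|\pd_t\nabla^2\Psi|\leq Q$ for $|y|\leq R$. Consequently,
\begin{equation}\label{E.Psi}
|\Psi|+|\pd_t\Psi|+|y||\nabla\Psi|\leq Q|y|^2\qquad\text{for }|y|\leq R\,.
\end{equation}

\emph{The second moment.} Let $m_2:=\sup_{t\leq t_1}\int|y|^2\varrho\dd y$, and let $\mathcal E(t)$ be the change of $\iint\log|y-y'|\,\varrho(y)\varrho(y')$ between the times $0$ and $t$. Using that $\int(K*\varrho)\varrho=0$ and $v_0\cdot\int\nabla\Psi\,\varrho=0$, one computes
\[
\frac{\mathrm d}{\mathrm dt}\Big(\frac{\varpi_j}{4\pi}\,\mathcal E+\int\Psi\varrho\dd y\Big)=\int\pd_t\Psi\,\varrho\dd y\,.
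\]
Hence $\mathcal E\leq Qm_2$, by \eqref{E.Psi} and the lower bound for $|\varpi_j|$. Write $\log\frac{|y|}{2r}=\log_+\frac{|y|}{2r}-\log_+\frac{2r}{|y|}$. By the Riesz rearrangement inequality~\cite[Theorem~3.7]{LL}, the interaction energy of the radially decreasing kernel $\log_+\frac{2r}{|y|}$ is largest for the initial disk. The kernel $\log_+\frac{|y|}{2r}$ does not contribute at time $0$. Thus
\[
\mathcal E\geq\iint\log_+\frac{|y-y'|}{2r}\,\varrho(y)\varrho(y')\dd y\dd y'\,.
\]
Separating the pairs with $|y-y'|\leq4r$, we get
\[
2\int|y|^2\varrho=\iint|y-y'|^2\varrho(y)\varrho(y')\leq16r^2+\frac{4R^2}{\log2}\,\mathcal E\leq16r^2+QR^2m_2\,.
\]
Therefore $m_2\lesssim r^2$ and $|v_0|\leq Qr$.

\emph{The mass far from the center.} Let $\psi:=\log(|y|/R)+2\pi\Psi/\varpi_j-Rt$. By \eqref{E.Psi}, for $|y|\leq R$ we have $\pd_t\psi\leq0$ and $\psi=\log(|y|/R)+o(1)$. Moreover,
\[
v=\frac{\varpi_j}{2\pi}\nabla^\perp\psi+\tilde v\,,\qquad\tilde v(y):=\varpi_j\int\big(K(y-y')-K(y)\big)\varrho(y')\dd y'+v_0\,,
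\]
and so
\begin{equation}\label{E.psi}
(\pd_t+v\cdot\nabla)\psi\leq\tilde v\cdot\nabla\psi\,.
\end{equation}
Let $g$ be a smooth nondecreasing function of $\psi$ that equals $0$ for $\psi\leq-5$ and $1$ for $\psi\geq-4$. In $B_R(0)$, $g$ vanishes for $|y|\leq e^{-6}R$, equals $1$ for $|y|\geq e^{-3}R$, and satisfies $|\nabla^kg|\lesssim R^{-k}$ for $k=1,2$. By \eqref{E.psi} and symmetrization, $\mu:=\int g\varrho$ satisfies
\[
\dot\mu\leq\frac{\varpi_j}2\iint k(y,y')\varrho(y)\varrho(y')+v_0\cdot\int\nabla g\,\varrho\,,
\]
where
\[
k(y,y'):=(\nabla g(y)-\nabla g(y'))\cdot K(y-y')-\nabla g(y)\cdot K(y)-\nabla g(y')\cdot K(y')\,.
\]
This kernel is symmetric and $O(R^{-2})$. If $|y'|\leq e^{-7}R$, it equals $\nabla g(y)\cdot(K(y-y')-K(y))$, which is $O(R^{-3}|y'|)$ and vanishes unless $|y|\geq e^{-6}R$. In all cases,
\[
|k(y,y')|\lesssim R^{-5}\big(|y|^2|y'|+|y||y'|^2\big)\,.
\]
Since $|\nabla g|\lesssim R^{-3}|y|^2$, $m_2\lesssim r^2$ and $\mu(0)=0$, we conclude that $\mu\lesssim R^{-5}r^3$.

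\emph{The support.} Let $e^{-2}R\leq|y|\leq R$. The points with $|y'|\leq e^{-3}R$ contribute $O(r/R^2)$ to $\tilde v(y)$. The remaining points carry mass at most $\mu$, so they contribute at most $C(\|\varrho\|_{L^\infty}\mu)^{1/2}+C\mu/R$. Hence $|\tilde v(y)|\lesssim R^{-3}r^{1/2}$. By \eqref{E.psi}, $\psi$ increases along trajectories in this annulus at a rate at most $CR^{-4}r^{1/2}=o(1)$. To go from $|y|=e^{-2}R$ to $|y|=R/2$, a particle would need to increase $\psi$ by $2-\log2-o(1)$. For large $N$ this cannot happen before time $T$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, \emph{Comm. Pure Appl. Math.} 20 (1967), 207--229.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

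\bibitem{BP} D. Benedetto and M. Pulvirenti, From vortex layers to vortex sheets, \emph{SIAM J. Appl. Math.} 52 (1992), 1041--1056.

\bibitem{CHL} R. E. Caflisch, T. Y. Hou and J. Lowengrub, Almost optimal convergence of the point vortex method for vortex sheets using numerical filtering, \emph{Math. Comp.} 68 (1999), 1465--1496.

\bibitem{CLS} R. E. Caflisch, M. C. Lombardo and M. Sammartino, Vortex layers of small thickness, \emph{Comm. Pure Appl. Math.} 73 (2020), 2104--2179.

\bibitem{CL} R. E. Caflisch and J. Lowengrub, Convergence of the vortex method for vortex sheets, \emph{SIAM J. Numer. Anal.} 26 (1989), 1060--1080.

\bibitem{CO} R. E. Caflisch and O. F. Orellana, Singular solutions and ill-posedness for the evolution of vortex sheets, \emph{SIAM J. Math. Anal.} 20 (1989), 293--307.

\bibitem{CS} R. E. Caflisch and M. Sammartino, Vortex layers in the small viscosity limit, in \emph{WASCOM 2005}, World Scientific, 2006, 59--70.

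\bibitem{Cartan} H. Cartan, Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes, \emph{Bull. Soc. Math. France} 85 (1957), 77--99.

\bibitem{Chemin} J.-Y. Chemin, \emph{Perfect incompressible fluids}, Oxford University Press, 1998.

\bibitem{Delort} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, \emph{J. Amer. Math. Soc.} 4 (1991), 553--586.

\bibitem{EFM} A. Enciso, A. J. Fern\'andez and D. Meyer, Desingularization of vortex sheets for the 2D Euler equations, arXiv:2505.18655.

\bibitem{EFM3} A. Enciso, A. J. Fern\'andez and D. Meyer, Vortex-sheet desingularization for three-dimensional ideal fluids, arXiv:2607.19233.

\bibitem{FJR} E. B. Fabes, B. F. Jones and N. M. Rivi\`ere, The initial value problem for the Navier--Stokes equations with data in $L^p$, \emph{Arch. Rational Mech. Anal.} 45 (1972), 222--240.

\bibitem{Gallay} T. Gallay, Interaction of vortices in weakly viscous planar flows, \emph{Arch. Ration. Mech. Anal.} 200 (2011), 445--490.

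\bibitem{IKS} B. Ingimarson, I. Kukavica and M. Sammartino, Persistence of conormal analyticity for the Euler equations in the half-space, arXiv:2610.14408.

\bibitem{Lebeau} G. Lebeau, R\'egularit\'e du probl\`eme de Kelvin--Helmholtz pour l'\'equation d'Euler 2d, \emph{ESAIM Control Optim. Calc. Var.} 8 (2002), 801--825.

\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, second edition, American Mathematical Society, 2001.

\bibitem{LNS} M. C. Lopes Filho, H. J. Nussenzveig Lopes and S. Schochet, A criterion for the equivalence of the Birkhoff--Rott and Euler descriptions of vortex sheet evolution, \emph{Trans. Amer. Math. Soc.} 359 (2007), 4125--4142.

\bibitem{Lunardi} A. Lunardi, \emph{Analytic semigroups and optimal regularity in parabolic problems}, Birkh\"auser, 1995.

\bibitem{MM} Y. Maekawa and A. Mazzucato, The inviscid limit and boundary layers for Navier--Stokes flows, arXiv:1610.05372.

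\bibitem{Majda} A. J. Majda, Remarks on weak solutions for vortex sheets with a distinguished sign, \emph{Indiana Univ. Math. J.} 42 (1993), 921--939.

\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and incompressible flow}, Cambridge University Press, 2002.

\bibitem{MP} C. Marchioro and M. Pulvirenti, Vortices and localization in Euler flows, \emph{Comm. Math. Phys.} 154 (1993), 49--61.

\bibitem{Meyer} D. Meyer, Long time confinement of multiple concentrated vortices, arXiv:2506.01477.

\bibitem{Morrey} C. B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.

\bibitem{Nishida} T. Nishida, A note on a theorem of Nirenberg, \emph{J. Differential Geom.} 12 (1977), 629--633.

\bibitem{SSBF} C. Sulem, P.-L. Sulem, C. Bardos and U. Frisch, Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability, \emph{Comm. Math. Phys.} 80 (1981), 485--516.

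\bibitem{Wu} S. Wu, Mathematical analysis of vortex sheets, \emph{Comm. Pure Appl. Math.} 59 (2006), 1065--1206.

\end{thebibliography}

\end{document}
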